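\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\rme}{{\rm e}}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\Prob}{{\rm Prob}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\Proof}{\noindent\underline{Proof}\hskip 0.1in}
\newcommand{\Note}{\noindent\underline{Note}\hskip 0.1in}
\newcommand{\finish}{\hfill$\Box$\medskip}

\title{Pseudospectra and a Variational Weyl Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the limiting eigenvalue distribution of non-self-adjoint
semi-classical difference operators, in any dimension and with no
symmetry assumption, after adding a very small random potential.
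The Weyl law is replaced by a convex variational problem. For
constant coefficients this proves the amoeba formula, a
multi-dimensional form of the Schmidt--Spitzer theorem. We also
determine, in terms of interior and boundary pseudospectra, exactly
when the ordinary Weyl law survives.
\end{abstract}

\section{Introduction}

Davies \cite{dav} constructed two kinds of pseudo-eigenfunctions
for a semi-classical operator with symbol
$\sigma=\sigma_1+i\sigma_2$. The interior ones occur where
$\{\sigma_1,\sigma_2\}>0$, and the boundary ones where a first
order term satisfies an exit condition. Trefethen and Chapman
\cite{TC} found parallel results for difference operators, or
twisted Toeplitz matrices, and Galkowski \cite{gal} studied
boundary pseudospectra in several dimensions. Such results show
where a tiny perturbation is able to put an eigenvalue. They do
not say where the eigenvalues go.

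For a random perturbation which couples all parts of phase space
the answer is known: the eigenvalues obey the Weyl law
\cite{HS,BPZ,SV}. Sj\"ostrand \cite{sjo} proved the same for a
random potential added to a semi-classical differential or
pseudodifferential operator, provided
$\sigma(u,-\xi)=\sigma(u,\xi)$; see \cite{sjo2,vog} for surveys.
This symmetry excludes the first order terms responsible for
boundary pseudospectra, and it cannot simply be dropped.
Conjugation by a weight $\rme^{\psi/h}$ leaves both the potential
and the eigenvalues unchanged, but it changes the symbol to
$\sigma(u,\xi-i\nabla\psi)$, and so changes the Weyl prediction.

We prove that, for difference operators, these weights are the only
obstruction. In the scalar case the logarithmic potential of the
limiting eigenvalue distribution is
\[
U(z)=\inf_\psi\ (2\pi)^{-N}\int\!\!\int
\log|\sigma(u,\xi-i\nabla\psi(u))-z|\rmd\xi\rmd u .
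\]
The optimal weight depends on $z$. The theorem allows matrix-valued
symbols, variable coefficients and any Lipschitz region.

The constant coefficient case has its own history. For scalar
symbols in one dimension the limit exists without any perturbation,
and was found by Schmidt and Spitzer \cite{SS} and Hirschman
\cite{hir}; see \cite{GK} for random tridiagonal matrices. In
higher dimensions Wang, Song and Wang \cite{WSW} proposed, on
heuristic and numerical grounds, that the limit is obtained by
minimizing the Ronkin function of $\det(\sigma-z)$. This is their
amoeba formula for the non-Hermitian skin effect. Some genericity
is needed, since the unperturbed limit may depend on the shape of
the region \cite{XXH}. We show that a vanishingly small random
potential suffices. We know of no earlier proof of this, and no
earlier statement of the variable coefficient law. The latter has
the same form as the variational principle for dimers
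\cite{CKP,KOS}, which rests on a positivity that is absent here.

The argument has three steps. Section 3 shows that, after a random
diagonal perturbation, the resolvent of any matrix is polynomially
bounded in some weighted norm. Nothing is known about the
regularity of that weight. Section 4 therefore passes to a dual
variational problem, and Section 5 uses it to obtain a lower bound
valid for all weights. Section 6 contains the applications. We do
not treat differential operators in the continuum, or potentials
supported only on the boundary.

\section{A Variational Weyl Law}

Let $X$ be a bounded Lipschitz region in $\R^N$, and put
$X_h=\{n\in\Z^N:hn\in X\}$. We use the maximum norm on $\Z^N$.
Define $L_h$ on $l^2(X_h,\C^d)$ by
\[
(L_hf)(n)=\sum_{|k|\leq r}a_k(hn)f(n+k),
\]
where $f=0$ outside $X_h$ and the $a_k$ are Lipschitz functions on
$\overline X$ whose values are $d\times d$ matrices. The rows and
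columns of $L_h$ are labelled by pairs $i=(n,\alpha)$ with
$1\leq\alpha\leq d$. Its symbol is
\[
\sigma(u,\xi)=\sum_{|k|\leq r}a_k(u)\rme^{ik\cdot\xi}.
\]
We make two non-degeneracy assumptions.

\begin{description}
\item[(H1)] Draw a directed edge from $(n,\alpha)$ to a different
point $(n+k,\beta)$ whenever the $(\alpha,\beta)$ entry of $a_k$
vanishes nowhere on $\overline X$. Then every point of
$\Z^N\times\{1,\dots,d\}$ can be reached from every other.

\item[(H2)] For almost every $z\in\C$, the convex hull $\Pi$ of the
frequencies occurring in the trigonometric polynomial
$\det(\sigma(u,\xi)-z)$ is independent of $u\in\overline X$, and
has $0$ in its interior.
\end{description}

If $d=1$, both hold when each $a_k$ with $k\neq0$ is identically
zero or nowhere zero, and the $k$ of the second type generate
$\Z^N$ as a semigroup.

Let $V$ be a diagonal matrix whose entries $v_i$ are independent
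and satisfy
\begin{equation}
|v_i|\leq1,\qquad \Prob(|v_i-w|\leq t)\leq C_0t
\quad(w\in\C,\ t>0).\label{noise}
\end{equation}
For example they may be real and uniformly distributed on $[-1,1]$.
Writing $\langle\cdot\rangle$ for the mean over
$\xi\in[0,2\pi]^N$, we define
\begin{eqnarray}
R(u,\mu,z)&=&\big\langle\log|\det(\sigma(u,\xi-i\mu)-z)|\big\rangle,
\qquad\mu\in\R^N,\nonumber\\
U(z)&=&\inf\Big\{\int_XR(u,\nabla\psi(u),z)\rmd u:
\psi\in C^\infty(\R^N,\R)\Big\}.\label{Udef}
\end{eqnarray}

\begin{theorem}\label{main}
Assume (H1), (H2) and (\ref{noise}). For every $\gamma>0$ there
exists $\kappa>0$ such that, if $\delta=\delta(h)$ satisfies
\[
\exp(-h^{-\kappa})\leq\delta\leq h^\gamma,
\]
then for almost every $z\in\C$
\begin{equation}
h^N\log|\det(L_h+\delta V-z)|\to U(z)\label{detlimit}
\end{equation}
in probability as $h\to0$. The distribution
$\nu=(2\pi)^{-1}\Delta U$ is a compactly supported positive measure
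of mass $d|X|$, and its logarithmic potential equals $U$ almost
everywhere. The eigenvalues $\lambda_j$ of $L_h+\delta V$, repeated
according to algebraic multiplicity, satisfy
\[
h^N\sum_jf(\lambda_j)\to\int f\rmd\nu
\]
in probability, for every continuous function $f$ on $\C$.
\end{theorem}

\Note The limit does not depend on the boundary conditions. The
proof is unaffected if the entries of $L_h$ within a bounded number
of sites of the boundary are changed, provided they remain bounded
and of range $r$.

\section{Weighted Pseudospectra}

If $T$ is a matrix and $\phi$ is a real function on its index set,
we put $T^\phi=\rme^{-\phi}T\rme^\phi$, so that
\[
T^\phi(i,j)=T(i,j)\rme^{\phi(j)-\phi(i)}.
\]
The principal submatrix on a set $I$ is denoted by $T_I$. Principal
minors are unchanged by the weight, and our first lemma is a
quantitative converse. The device of a shortest heavy cycle is
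taken from work on determinant maximization \cite{BLPST}.

\begin{lemma}\label{cycle}
If $G$ is an $m\times m$ matrix and $|\det G_I|\leq K^{|I|}$ for
all $I$, then $\|G^\phi\|\leq2m^4K$ for some $\phi$.
\end{lemma}

\Proof We may assume that $K=1$. The weight of a cycle of distinct
indices $i_1,\dots,i_k$, with $i_{k+1}=i_1$, is
$\prod_a|G(i_a,i_{a+1})|$. We claim that it never exceeds
$(2k^3)^k$.

Otherwise take a violating cycle with $k$ minimal, and let $I$ be
its set of indices. Clearly $k\geq2$. After a diagonal similarity
we may assume that all of the $|G(i_a,i_{a+1})|$ have the same
value $\lambda>2k^3$. Any other entry $G(i_a,i_b)$ of $G_I$,
followed by the arc from $i_b$ to $i_a$, forms a cycle of some
length $l<k$. By minimality
\[
|G(i_a,i_b)|/\lambda\leq(2l^3/\lambda)^l\leq(l/k)^{3l}
\leq8^{-\min(l,k-l)}.
\]
Each row and column contains one such entry for each $l$. Hence
$G_I/\lambda$ differs from a unitary matrix by at most
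$2\sum_{l\geq1}8^{-l}=2/7$ in norm. This gives
$|\det G_I|\geq(5\lambda/7)^k>1$, a contradiction.

Give the edge $(i,j)$ the length $\log(|G(i,j)|/2m^3)$. We have
shown that no cycle has positive length, so the greatest length
$\phi(i)$ of a path starting at $i$, the empty path included, is
finite. Since $\phi(i)\geq\log(|G(i,j)|/2m^3)+\phi(j)$, every entry
of $G^\phi$ is bounded by $2m^3$.
\finish

The next proof uses the rank one averaging familiar from the
Anderson model \cite{AM,min}.

\begin{theorem}\label{weighted}
Let $A$ be any $m\times m$ matrix, let $\delta>0$ and let $V$
satisfy (\ref{noise}). With probability at least $1-Cm^{-2}$, where
$C$ depends only on $C_0$, there exists $\phi$ such that
\[
\|((A+\delta V)^\phi)^{-1}\|\leq2m^{10}/\delta.
\]
\end{theorem}

\Proof Put $B=A+\delta V$. Almost surely no principal minor of $B$vanishes, by induction on its order. Let $G=B^{-1}$, let
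$I=\{i_1,\dots,i_k\}$, and let $B_j$ be $B$ with the rows and
columns $i_1,\dots,i_j$ deleted. Jacobi's identity gives
\[
\det G_I=\prod_{j=1}^k\frac{\det B_j}{\det B_{j-1}}
=\prod_{j=1}^k\frac1{\delta v_{i_j}-w_j},
\]
where $w_j$ does not depend on $v_{i_1},\dots,v_{i_j}$. By
(\ref{noise}) we have
${\bf E}|\delta v_i-w|^{-1/2}\leq C\delta^{-1/2}$ for all $w$.
Integrating over $v_{i_1},v_{i_2},\dots$ in that order yields
\[
{\bf E}|\det G_I|^{1/2}\leq(C\delta^{-1/2})^{|I|}.
\]
If $K=m^6/\delta$, the probability that $|\det G_I|>K^{|I|}$ for
some $I$ is therefore at most
$\sum_{k\geq1}\binom mk(Cm^{-3})^k=O(m^{-2})$. We now apply
Lemma~\ref{cycle}.
\finish

\section{The Dual Problem}

In this section and the next we fix a number $z$ for which (H2)
holds, and omit it from the notation. For $0<\eps\leq1$ we put
\[
p=\sigma(u,\xi-i\mu)-z,\qquad
R_\eps(u,\mu)=\tfrac12\big\langle\log\det(\eps^2+p^*p)\big\rangle .
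\]
The function $R_\eps$ is smooth in $\mu$, and decreases to $R$ as
$\eps\to0$. Let $c=1/(4dr)$. We need some standard facts about the
Ronkin function $R$; compare \cite{PR}.

\begin{lemma}\label{ronkin}
The function $R$ is continuous, is convex in $\mu$, and satisfies
\begin{equation}
|R(u,\mu)-\max_{k\in\Pi}k\cdot\mu|\leq C.\label{growth}
\end{equation}
Uniformly for $u\in\overline X$ and bounded $\mu$,
\begin{equation}
\big\langle\tr\eps^2(\eps^2+p^*p)^{-1}\big\rangle\leq C\eps^c.
\label{few}
\end{equation}
\end{lemma}

\Proof Let $P$ be a trigonometric polynomial with frequencies
$|k|\leq dr$, whose largest coefficient has modulus $A>0$. Then
\[
\big|\langle\log|P|\rangle-\log A\big|\leq C,\qquad
\langle|P|^{-c}\rangle\leq CA^{-c}.
\]
In one variable these bounds follow by splitting $P$ into at most
$2dr$ linear factors and using Jensen's formula and H\"older's
inequality. The general case follows by integrating one variable at
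a time.

Take $P=\det p$. By (H2) the coefficients of $\det(\sigma-z)$ at
the vertices of $\Pi$ are bounded away from zero, so the first
bound gives (\ref{growth}). The second gives uniform integrability
of $\log|P|$, and hence continuity. It also gives (\ref{few}),
since every singular value $t$ of $p$ satisfies
$\eps^2/(\eps^2+t^2)\leq(\eps/t)^c\leq C\eps^c|\det p|^{-c}$.
Convexity holds because $\log|\det p|$ is plurisubharmonic in
$\xi-i\mu$.
\finish

It follows that $R$ is uniformly Lipschitz in $\mu$ and that $U$ is
finite. Put
\[
S(u,J)=\inf_\mu\{R(u,\mu)-J\cdot\mu\}.
\]
This is concave in $J$. By (\ref{growth}) it is bounded for
$J\in\Pi$ and equals $-\infty$ elsewhere. When $J$ lies in a
compact subset of the interior of $\Pi$, the infimum may be
restricted to a fixed ball. Thus $S$ is continuous on
$\overline X\times{\rm int}\,\Pi$.

By a \emph{current} we mean a field $J\in C_c^\infty(X,\R^N)$ with
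zero divergence and with values in ${\rm int}\,\Pi$.

\begin{lemma}\label{dual}
We have $U=\sup\int_XS(u,J(u))\rmd u$, the supremum being over all
currents.
\end{lemma}

\Proof Each of the integrals is at most $U$, because
$\int J\cdot\nabla\psi=0$.

For the converse, $\mathcal I(w)=\int_XR(u,w(u))\rmd u$ is a
continuous convex function on $L^1(X,\R^N)$, and is at least $U$ on
the subspace of gradients. By the Hahn--Banach theorem there exists
$J_0\in L^\infty$, annihilating this subspace, such that
$\mathcal I(w)\geq U+\int J_0\cdot w$ for all $w$. Minimizing
pointwise over $|w(u)|\leq t$ and letting $t\to\infty$, we obtain
\[
\int_XS(u,J_0(u))\rmd u\geq U.
\]
In particular $J_0\in\Pi$ almost everywhere. Its extension by zero
has zero divergence on $\R^N$.

Let $J_1=(1-\theta)J_0$ for small $\theta>0$. By concavity this
reduces the integral by at most $O(\theta)$. Since $X$ is Lipschitz
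there is a smooth vector field, transversal to $\partial X$, whose
flow $\Phi_t$ maps $\overline X$ into $X$ for small $t>0$. The
transported field
\[
\big((\det D\Phi_t)^{-1}D\Phi_t\,J_1\big)\circ\Phi_t^{-1}
\]
has zero divergence and compact support in $X$. It takes values in
$(1-\theta/2)\Pi$ for small $t$, and tends to $J_1$ in $L^1$.
Mollifying it produces currents with the same properties, and we
conclude by the continuity of $S$.
\finish

\section{Estimating the Determinant}

Let $B=L_h+\delta V-z$, a uniformly bounded matrix of order
$m\sim d|X|h^{-N}$. The upper bound in (\ref{detlimit}) is the easy
one.

\begin{lemma}\label{upper}
We have $\limsup_{h\to0}h^N\log|\det B|\leq U$, uniformly in $V$.
\end{lemma}

\Proof Fix a smooth $\psi$, and put $\phi(n,\alpha)=\psi(hn)/h$ and
$T=B^\phi$. The $(n,n+k)$ block of $T+z$ is
$a_k(hn)\rme^{k\cdot\nabla\psi(hn)}+o(1)$. Multiplying out shows
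that
\[
h^N\tr f(T^*T)\to\int_X\langle\tr f(p^*p)\rangle\rmd u,
\qquad\mu=\nabla\psi(u),
\]
for polynomials $f$, and hence for all continuous $f$. Taking
$f(t)=\frac12\log(\eps^2+t)$, we find that the upper limit is at
most $\int R_\eps(u,\nabla\psi)\rmd u$. We let $\eps\to0$ and then
minimize over $\psi$.
\finish

For the lower bound we suppose that we are given $\phi$ and
$\Lambda\geq\log m$ such that
\begin{equation}
\|(B^\phi)^{-1}\|\leq\rme^\Lambda.\label{good}
\end{equation}
No constants below depend on $h$, $V$, $\phi$ or $\Lambda$. Let
$X_h'$ consist of the sites whose distance from
$\Z^N\setminus X_h$ exceeds a sufficiently large constant. For
$n\in X_h'$ put
\[
g(n)=\max\{|\phi(n+k,\beta)-\phi(n,\alpha)|:
|k|\leq r,\ 1\leq\alpha,\beta\leq d\}.
\]

\begin{lemma}\label{grad}
We have $\sum_{n\in X_h'}g(n)\leq C\Lambda h^{-N}$.
\end{lemma}

\Proof The singular values $t_j$ of $B^\phi$ are at least
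$\rme^{-\Lambda}$, and their product is $|\det B|\leq C^m$.
Therefore $\sum_j\log^+t_j\leq C\Lambda m$. The same bound holds
for the singular values of any submatrix.

Let $k,\alpha,\beta$ specify an edge in (H1). Select the rows
$(n,\alpha)$ and columns $(n+k,\beta)$, where $n,n+k\in X_h$ and
$n$ lies in one coset of $(2r+1)\Z^N$. This submatrix is diagonal,
and its entries have moduli at least
$C^{-1}\rme^{\phi(n+k,\beta)-\phi(n,\alpha)}$. Adding over the
cosets gives
\[
\sum_n\big(\phi(n+k,\beta)-\phi(n,\alpha)\big)_+\leq C\Lambda m.
\]
By (H1), the two points in each difference defining $g(n)$ are
joined, in both directions, by translates of finitely many fixed
paths. The lemma follows by summing along these paths.
\finish

For $Y\subseteq X_h$, let $B_Y$ be the principal submatrix on
$Y\times\{1,\dots,d\}$, and define
\[
F_Y(s,\phi)=\tfrac12\log\det
\big(\rme^{-2s}+(B_Y^\phi)^*B_Y^\phi\big).
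\]
By the Cauchy--Binet formula this determinant is a sum, with
non-negative coefficients, of exponentials of linear functions of
$(s,\phi)$. Hence $F_Y$ is jointly convex. We shall bound it below
by a tangent plane at a linear weight, where everything can be
computed.

Fix a current $J$, on which the constants may now depend. Put
\[
b=\tfrac13\min(\gamma,\tfrac14),\qquad\eps=h^b,\qquad
\ell=\lfloor h^{-1/2}\rfloor,
\]
so that
\begin{equation}
\eps^{-2}(h^{1/4}+\delta)\leq2\eps.\label{sizes}
\end{equation}
Let $Z\subseteq X_h'$ be a lattice cube of side $\ell$. Let $Y$ be
obtained from $Z$ by removing a border of width $r$, and let
$Z^\flat$ be the set of sites in $Z$ within distance $h^{-1/4}$ of
its complement. Finally let $D\phi(n)$ be the vector with
components $\phi(n+e_j,1)-\phi(n,1)$.

\begin{lemma}\label{cube}
If $u\in hZ$, $s\geq0$ and $h$ is small, then
\begin{eqnarray*}
F_Y(s,\phi)&\geq&|Y|\,S(u,J(u))+J(u)\cdot\sum_{n\in Z}D\phi(n)\\
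&&-C\eps^c\Big\{(1+s)|Z|+\sum_Zg\Big\}-C\eps^{-1}\sum_{Z^\flat}g .
\end{eqnarray*}
\end{lemma}

\Proof Choose $\mu$ to minimize $R_\eps(u,\mu)-J(u)\cdot\mu$. Since
$R_\eps\geq R$ and $R_\eps(u,0)\leq C$, (\ref{growth}) shows that
the minimum is attained and that $|\mu|\leq C$. We have
\begin{equation}
\nabla_\mu R_\eps(u,\mu)=J(u),\qquad
R_\eps(u,\mu)-J(u)\cdot\mu\geq S(u,J(u)).\label{slope}
\end{equation}
Put $\phi_0(n,\alpha)=\mu\cdot n$, $\rme^{-s_0}=\eps$,
$T=B_Y^{\phi_0}$ and $\chi=\phi-\phi_0$. Convexity gives
\begin{equation}
F_Y(s,\phi)\geq F_Y(s_0,\phi_0)-s\,\tr\eps^2(\eps^2+T^*T)^{-1}
+\sum_{i,i'}j(i,i')\{\chi(i')-\chi(i)\},\label{tangent}
\end{equation}
where
\[
j(i,i')=\Re\big\{T(i,i')\,[(\eps^2+T^*T)^{-1}T^*](i',i)\big\}
=O(\eps^{-1}).
\]

Let $T_\infty$ be the translation invariant operator on
$l^2(\Z^N,\C^d)$ with symbol $p$, and let $T_0$ be its compression
to $Y$. Then $\|T-T_0\|\leq C(h^{1/2}+\delta)$. The quantities in
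(\ref{tangent}) are obtained by applying the functions
\[
\log(\eps^2+x^2),\qquad\frac{\eps^2}{\eps^2+x^2},\qquad
\frac x{\eps^2+x^2}
\]
to the self-adjoint matrix
$\left(\begin{smallmatrix}0&T\\T^*&0\end{smallmatrix}\right)$.
Replacing $T$ by $T_0$ changes the normalized traces of the first
two by $O(\eps^{-1}\|T-T_0\|)$, by the min-max principle. It
changes the third by $O(\eps^{-2}\|T-T_0\|)$ in norm, by the
resolvent identity.

All three functions are analytic for $|\Im x|<\eps$. Since $b<1/4$,
Bernstein's theorem approximates them on any fixed interval, with
error $O(h^\infty)$, by polynomials of degree at most
$h^{-1/4}/4r$. In rows belonging to $Y\setminus Z^\flat$, such
polynomials have the same entries for $T_0$ as for $T_\infty$. The
remaining rows form a proportion $O(h^{1/4})$ of the whole. Using
(\ref{sizes}) and (\ref{few}) we deduce that
\begin{equation}
F_Y(s_0,\phi_0)=|Y|\{R_\eps(u,\mu)+O(\eps)\},\qquad
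\tr\eps^2(\eps^2+T^*T)^{-1}\leq C\eps^c|Y|,\label{traces}
\end{equation}
and that, for $n\in Y\setminus Z^\flat$,
\begin{equation}
j((n,\alpha),(n+k,\beta))=j_{k\alpha\beta}+O(\eps).\label{bulk}
\end{equation}
Here $j_{k\alpha\beta}=O(\eps^{-1})$ is the corresponding quantity
for $T_\infty$, and does not depend on $n$.

Let $q=(\eps^2+p^*p)^{-1}p^*$. Taking Fourier transforms,
\begin{equation}
\sum_{k,\alpha,\beta}j_{k\alpha\beta}\,k
=\Re\langle\tr q\nabla_\mu p\rangle=\nabla_\mu R_\eps(u,\mu)=J(u).
\label{flux}
\end{equation}
Similarly, if $y={\rm diag}(y_1,\dots,y_d)$ is real, then
\begin{equation}
\Big|\sum_{k,\alpha,\beta}j_{k\alpha\beta}(y_\beta-y_\alpha)\Big|
=|\langle\tr y(qp-pq)\rangle|\leq C\eps^c\|y\|.\label{internal}
\end{equation}
The last step uses (\ref{few}) and the identity
\[
qp-pq=\eps^2(\eps^2+pp^*)^{-1}-\eps^2(\eps^2+p^*p)^{-1}.
\]

We take $y_\alpha=\sum_{n\in Y}\{\phi(n,\alpha)-\phi(n,1)\}$, so
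that $\|y\|\leq\sum_Zg$. Writing $k$ as a sum of unit steps, we
have
\[
\sum_{n\in Y}\{\phi(n+k,\beta)-\phi(n,\alpha)\}
=k\cdot\sum_{Z}D\phi+y_\beta-y_\alpha
+O\Big(\sum_{Z^\flat}g\Big).
\]
Together with (\ref{bulk}), (\ref{flux}) and (\ref{internal}), this
gives
\[
\sum_{i,i'}j(i,i')\{\phi(i')-\phi(i)\}
=J(u)\cdot\sum_ZD\phi
+O\Big(\eps^c\sum_Zg+\eps^{-1}\sum_{Z^\flat}g\Big).
\]
By (\ref{bulk}) and (\ref{flux}), the same sum with $\phi_0$ in
place of $\phi$ equals $|Y|\{J(u)\cdot\mu+O(\eps)\}$. We substitute
these results and (\ref{traces}) into (\ref{tangent}), and apply
(\ref{slope}).
\finish

\begin{lemma}\label{lower}
If (\ref{good}) holds and $J$ is a current, then as $h\to0$
\[
h^N\log|\det B|\geq\int_XS(u,J(u))\rmd u-C\Lambda h^{bc}-o(1).
\]
\end{lemma}

\Proof Put $s=2\Lambda$. By (\ref{good}),
\[
F_{X_h}(s,\phi)\leq\log|\det B|+m\rme^{-2\Lambda}
\leq\log|\det B|+1.
\]
Tile $\Z^N$ by cubes of side $\ell$, retain those cubes $Z$ which
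lie in $X_h'$, and choose $u_Z\in hZ$. By averaging over the
translates of the tiling and using Lemma~\ref{grad}, we may arrange
that
\begin{equation}
\sum_Z\sum_{Z^\flat}g\leq Ch^{1/4}\Lambda h^{-N}.\label{edges}
\end{equation}
The sets $Y$ cover all but $O(h^{1/2-N})$ sites of $X_h$, and the
submatrix of $B$ on their union is block diagonal. Since
$\log\det(1+\rme^{2s}T^*T)$ does not increase when $T$ is replaced
by a submatrix,
\[
F_{X_h}(s,\phi)\geq\sum_YF_Y(s,\phi)-Csh^{1/2-N}.
\]
We apply Lemma~\ref{cube} to each term. The errors add up to
$O(\eps^c\Lambda h^{-N})$, by Lemma~\ref{grad}, (\ref{edges}) and
(\ref{sizes}). The leading terms, multiplied by $h^N$, converge to
$\int_XS(u,J(u))\rmd u$.

It remains to dispose of the terms linear in $\phi$. Let $J_j^h(n)$
be the mean of $J_j$ over the common face of the cubes of side $h$
centred at $hn$ and $h(n+e_j)$. The divergence theorem gives
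$\sum_j\{J_j^h(n)-J_j^h(n-e_j)\}=0$. Since $J$ has compact support
in $X$, summation by parts shows that
$\sum_Z\sum_{n\in Z}J^h(n)\cdot D\phi(n)=0$ for small $h$. But
$J^h(n)=J(u_Z)+O(h^{1/2})$ on $Z$, so Lemma~\ref{grad} yields
\[
\sum_ZJ(u_Z)\cdot\sum_{n\in Z}D\phi(n)=O(h^{1/2}\Lambda h^{-N}).
\]
This completes the proof.
\finish

\noindent\underline{Proof of Theorem~\ref{main}}\hskip 0.1in
Choose $0<\kappa<bc$. By Theorem~\ref{weighted}, with probability
tending to $1$ the bound (\ref{good}) holds for some $\phi$, with
$\Lambda=\log(2m^{10}/\delta)=O(h^{-\kappa})$. Then
$\Lambda h^{bc}\to0$, and (\ref{detlimit}) follows from
Lemmas~\ref{dual}, \ref{upper} and \ref{lower}.

We now let $z$ vary. The left side $U_h$ of (\ref{detlimit}) is the
logarithmic potential of the measure $\nu_h$ which gives mass $h^N$
to each eigenvalue. These measures are supported in a fixed disc
and their masses tend to $d|X|$. Hence the $U_h$ are bounded in
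$L^2(D)$ for every disc $D$, uniformly in $V$. By uniform
integrability, ${\bf E}\|U_h-U\|_{L^1(D)}\to0$. Since
$\nu_h=(2\pi)^{-1}\Delta U_h$, the measures converge weakly to
$\nu$ in probability. Their potentials then converge locally in
$L^1$ to that of $\nu$, which must equal $U$ almost everywhere.
\finish

\section{The Connection with Interior and Boundary Pseudospectra}

We start with the amoeba formula.

\begin{corollary}\label{amoeba}
If the coefficients $a_k$ are constant then, under the conditions
of Theorem~\ref{main}, the normalized eigenvalue distribution of
$L_h+\delta V$ converges in probability to
\[
\frac1{2\pi d}\,\Delta_z\min_{\mu\in\R^N}
\big\langle\log|\det(\sigma(\xi-i\mu)-z)|\big\rangle .
\]
In particular the limit does not depend on the shape of $X$.
\end{corollary}

\Proof The integral in (\ref{Udef}) is at least
$|X|\min_\mu R(\mu,z)$, and a linear function $\psi$ achieves this
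value.
\finish

We say that the Weyl law holds if $\nu$ is the distribution of the
eigenvalues of $\sigma(u,\xi)$ with respect to
$(2\pi)^{-N}\rmd u\rmd\xi$. Equivalently, $\psi=0$ is a minimizer
in (\ref{Udef}) for almost every $z$. If $\sigma(u,-\xi)$ is the
transpose of $\sigma(u,\xi)$ then $R$ is even in $\mu$, so the Weyl
law holds. This is the discrete analogue of the theorem in
\cite{sjo}.

For $d=1$ we give a necessary and sufficient condition in terms of
the field
\[
W(u,z)=\Big\langle\Im\frac{\nabla_\xi\sigma(u,\xi)}
{\sigma(u,\xi)-z}\Big\rangle,
\]
which is defined for almost every $(u,z)$. Its $j$th component is
the mean winding number about $z$ of the curves
$\xi_j\mapsto\sigma(u,\xi)$.

\begin{theorem}\label{criterion}
Let $d=1$. Under the conditions of Theorem~\ref{main}, the Weyl law
holds if and only if, for almost every $z$,
\begin{equation}
\int_XW(u,z)\cdot\nabla\psi(u)\rmd u=0
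\qquad\mbox{for all }\psi\in C^\infty(\R^N,\R).\label{balance}
\end{equation}
\end{theorem}

\Proof The map $w\mapsto\log|w-\cdot\,|$ is continuously
differentiable from $\C$ into $L^1_{\rm loc}(\C)$. So for each $u$
the map $\mu\mapsto R(u,\mu,\cdot)$ has derivative $W(u,\cdot)$ in
$L^1_{\rm loc}(\C)$ at $\mu=0$. By convexity the one-sided partial
derivatives also exist pointwise. It follows that $R$ is
differentiable at $\mu=0$, with gradient $W$, for almost every
$(u,z)$. By dominated convergence, the integral in (\ref{balance})
is the derivative at $t=0$ of the convex function
$\int R(u,t\nabla\psi,z)\rmd u$. These derivatives all vanish if
and only if $0$ is a minimizer.
\finish

Condition (\ref{balance}) says that $W$ has no divergence in $X$
and no flux through $\partial X$. The two requirements correspond
to the two kinds of pseudo-eigenfunctions in \cite{dav}. For smooth
coefficients, the identity $\overline\partial w^{-1}=\pi\delta_0$
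gives
\[
{\rm div}_uW=2\pi\big\langle\{\sigma_1,\sigma_2\}\,
\delta_0(\sigma-z)\big\rangle
\]
in the sense of distributions, where $\delta_0$ is the Dirac
measure on $\C$ and
$\{\sigma_1,\sigma_2\}=\nabla_u\sigma_1\cdot\nabla_\xi\sigma_2
-\nabla_\xi\sigma_1\cdot\nabla_u\sigma_2$. The right side weighs
the points above $u$ which carry interior pseudo-eigenfunctions of
$L_h$ against those which do so for $L_h^*$. The normal component
of $W$ is a mean winding number at the boundary, and plays the role
of the exit condition. A net imbalance of either kind destroys the
Weyl law.

Our last result describes an effect which occurs neither in one
dimension nor for constant coefficients. It concerns a discrete
convection-diffusion operator.

\begin{corollary}
Let $\beta:\overline X\to\R^N$ be Lipschitz, and let
\[
(L_hf)(n)=\sum_{j=1}^N\big\{\rme^{\beta_j(hn)}f(n+e_j)
+\rme^{-\beta_j(hn)}f(n-e_j)\big\}.
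\]
Then $\nu$ is supported on the real axis if and only if $\beta$ is
a gradient.
\end{corollary}

\Proof We have $R(u,\mu,z)=R^0(\mu+\beta(u),z)$, where $R^0$ is
associated with the real symbol $2\sum_j\cos\xi_j$. The function
$R^0$ is convex, and even in each $\mu_j$, so it is smallest at
$\mu=0$. If $\beta$ is a gradient then it is an $L^1$ limit of
gradients of smooth functions. Hence $U(z)=|X|R^0(0,z)$, which is
the potential of a measure on $\R$.

Otherwise $N\geq2$, and by de Rham's theorem there is a current $J$
with $\int J\cdot\beta>0$. For $|t|\leq2$ the mean of
$\log|2\cos(\xi_j-i\mu_j)-t|$ over $\xi_j$ equals $|\mu_j|$, while
for other real $t$ it is smallest at $\mu_j=0$. Therefore
\[
R^0(\mu,0)\geq\max_jR^0(\mu_je_j,0)\geq R^0(0,0)+c_1|\mu|
\]
for some $c_1>0$. After multiplying $J$ by a small constant we thus
have $S(u,J)=R^0(0,0)+J\cdot\beta$ at $z=0$. The proof of
Lemma~\ref{ronkin} shows that $R^0$ and $S$ are also continuous in
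$z$. So Lemma~\ref{dual} gives $U(z)>|X|R^0(0,z)$ for all $z$ near
$0$.

For large $|z|$ the two sides are equal, since Cauchy's theorem
makes $R^0(\mu,z)$ constant on a ball containing the range of
$\beta$. If $\nu$ were supported on $\R$, both sides would agree
almost everywhere with functions harmonic off $\R$. They would then
coincide almost everywhere, which is a contradiction.
\finish

\end{document}
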